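\documentclass[11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\title{On Ringel's conjecture for hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ringel's conjecture, now a theorem for large $n$, says that every tree with $n$ edges decomposes $K_{2n+1}$. We prove its analogue for hypergraphs: for fixed $k\ge3$ and sufficiently large $n$, every tight $k$-uniform tree with $n$ edges decomposes the complete $k$-uniform hypergraph on $kn+k-1$ vertices. There is no restriction on the degrees of the tree. This settles, for large $n$, a conjecture of Ehard and Joos from 2020.
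\end{abstract}

\section{Introduction}
In 1963, Ringel conjectured that the edges of $K_{2n+1}$ can be partitioned into copies of any given tree with $n$ edges. This question has guided much of the work on decompositions into large sparse graphs. In this paper, we study its counterpart for hypergraphs.

A \emph{$k$-graph} is a family of $k$-sets, called edges, and $K_N^{(k)}$ is the complete $k$-graph on $N$ vertices. A \emph{$T$-decomposition} of a $k$-graph is a partition of its edges into copies of $T$. A single edge is a \emph{tight $k$-tree}. Larger tight $k$-trees arise by repeatedly adding an edge that consists of one new vertex and $k-1$ vertices of an existing edge. Thus tight $2$-trees are ordinary trees.

For graphs and large $n$, the problem is solved. Joos, Kim, K\"uhn and Osthus~\cite{JKKO} treated trees of bounded degree, and Allen, B\"ottcher, Clemens and Taraz~\cite{ABCT} treated almost all trees. The general case is due to Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and to Keevash and Staden~\cite{KS}. Ehard and Joos then proposed the following generalization.

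\begin{conj}[Ehard, Joos~{\cite[Section~8]{EJ}}]\label{conj}
For all $k,n\ge2$ and every tight $k$-tree $T$ with $n$ edges, $K^{(k)}_{kn+k-1}$ has a $T$-decomposition.
\end{conj}

For $k\ge3$, the known results give only partial information. The existence theorems for designs~\cite{GKLO,Ke} concern a fixed $T$, whereas here $T$ covers about a $1/k$ proportion of the vertices. The main theorem of~\cite{EJ} gives an approximate decomposition when $T$ has bounded vertex degrees. The recent decompositions of complete hypergraphs into tight Hamilton cycles~\cite{Ham,Ober} settle the case of a long tight path when $k\mid\binom{kn+k-1}{k-1}$: delete a vertex and cut each Hamilton path into $k$ parts.

We prove Conjecture~\ref{conj} for all large trees.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there exists $n_0$ such that, for every tight $k$-tree $T$ with $n\ge n_0$ edges, $K^{(k)}_{kn+k-1}$ has a $T$-decomposition.
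\end{theorem}

Our main tool is the theorem of Ehard, Glock and Joos~\cite{EGJ} on pseudorandom matchings, which we combine with the absorption method~\cite{RRS}. Small values of $n$ remain open.

\section{Preliminaries}
\subsection{Notation and tight trees}
Throughout, $T$ is as in Theorem~\ref{thm:main}, $V$ is a set of size $N:=kn+k-1$, and $M:=\binom N{k-1}$. Since $\binom Nk=Mn$, we have to embed $M$ \emph{copies} of $T$. We speak of \emph{edges} in $T$ and of \emph{$k$-sets} in $V$. A \emph{slot} is a pair $(c,v)$ of a copy and a vertex of $V$. Every $k$-set must be used exactly once and every slot at most once.

We write $S+v:=S\cup\{v\}$ and $S-v:=S\sm\{v\}$. A $j$-graph on $V$ is \emph{$\theta$-sparse} if every $(j-1)$-set lies in at most $\theta N$ of its members. The notation $a\ll b$ means that $a$ is small enough in terms of $b$. An event holds \emph{w.h.p.} if it fails with probability $n^{-\omega(1)}$, so we may intersect polynomially many such events.

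Two vertices of $T$ are \emph{adjacent} if they share an edge. Cliques, components, and the open and closed neighbourhoods $\Gamma(z)$ and $\Gamma[z]$ refer to this graph. A \emph{face} is a $(k-1)$-subset of an edge. The \emph{degree} of a vertex or face is the number of edges containing it. A \emph{leaf} is a vertex $x$ lying in only one edge $f$, and it is \emph{attached} to $f-x$.

Let $h_1$ be a face with the most leaves attached, and let $x_0$ be one of these leaves. A tight tree can be built starting from any of its edges. Hence we may order $V(T)$, starting with $h_1$, so that the earlier neighbours of each vertex $z$ form a clique $g(z)$, and the edges are the sets $f(z):=g(z)+z$ with $z\notin h_1$. The last vertex of $g(z)$ is the \emph{parent} of $z$, and $z$ is its \emph{child}. This defines a rooted tree on $V(T)$. If $y$ is the parent of $z$, then $g(z)\subseteq g(y)+y$. Consequently,
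\begin{equation}\label{eq:path}
\text{if $u\in g(w)$, then $u$ is an ancestor of $w$, and $u\in g(y)$ for all $y\neq u$ between $u$ and $w$.}
\end{equation}

For $Z\subseteq V(T)$, let $\partial Z$ be the set of vertices outside $Z$ with a later neighbour in $Z$. Say $Z$ is \emph{$\eps$-closed} if every vertex outside $Z$ has fewer than $2k$ neighbours in $Z$, and the degrees of the vertices in $\partial Z$ sum to at most $\eps n$.

\begin{lemma}\label{lem:closed}
Every set $Y$ with $h_1\subseteq Y\subseteq V(T)-x_0$ lies in an $\eps$-closed set $Z\subseteq V(T)-x_0$ with $|Z|\le C|Y|$, where $C=C(k,\eps)$.
\end{lemma}
\begin{proof}
Obtain $\operatorname{cl}(Y)$ by repeatedly adding a vertex with at least $2k$ neighbours in the current set. Any $s$ vertices span at most $ks$ adjacent pairs, so $|\operatorname{cl}(Y)|\le2|Y|$. Put $Y_0:=\operatorname{cl}(Y)$ and $Y_{i+1}:=\operatorname{cl}(Y_i\cup\partial Y_i)$, so $|Y_{i+1}|\le2k|Y_i|$. The sets $\partial Y_i$ are disjoint, so some $Y_i$ with $i\le k/\eps$ is $\eps$-closed. The leaf $x_0$ is never added.
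\end{proof}

\subsection{Required theorems}
We use the inequalities of Chernoff and McDiarmid, and the following consequence of Freedman's inequality~\cite{Fr}. Suppose a sum has adapted terms in $[0,b]$ whose conditional expectations total at most $m$. Then the sum differs from this total by more than $t$ with probability at most $2e^{-t^2/(2b(m+t))}$.

\begin{theorem}[Ehard, Glock, Joos~\cite{EGJ}]\label{thm:EGJ}
Let $\zeta\in(0,1)$, $r\ge2$ and $\kappa:=\zeta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $H$ be an $r$-graph with degrees at most $\Delta$, pair degrees at most $\Delta^{1-\zeta}$, and at most $\exp(\Delta^{\kappa^2})$ edges. Consider at most $\exp(\Delta^{\kappa^2})$ functions $\omega:E(H)\to\mathbb R_{\ge0}$, each with $\omega(E(H))\ge\Delta^{1+\zeta}\max\omega$. Then some matching $\mathcal M$ satisfies $\omega(\mathcal M)=(1\pm\Delta^{-\kappa})\omega(E(H))/\Delta$ for all of them.
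\end{theorem}

\begin{cor}\label{cor:nibble}
For all $r,C\in\mathbb N$ and $\eta\in(0,1)$ there is $\sigma>0$ such that the following holds for large $n$. Let $H$ be a multihypergraph with at most $n^C$ edges, each of size at most $r$. Let $\mu\ge0$ weight its edges so that each vertex has total weight at most $1$ and each pair of vertices at most $n^{-\eta}$. Given at most $n^C$ functions $\omega:E(H)\to[0,1]$, some matching $\mathcal M$ satisfies, for all of them,
\[\omega(\mathcal M)=(1\pm n^{-\sigma})\sum_e\mu(e)\omega(e)\pm n^{\eta}.\]
\end{cor}
\begin{proof}
Put $\Delta:=n^{C+1}$ and $\zeta:=\eta/(2C+2)$. Replace each $e$ by $\lfloor\mu(e)\Delta\rfloor$ copies, padded to size $r+1$ with private vertices. Add $\lceil\Delta^{1+\zeta}\rceil$ isolated edges on which every $\omega$ equals $1$. Apply Theorem~\ref{thm:EGJ} to the given functions and to the indicator of the isolated edges, and subtract.
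\end{proof}

The next lemma is a standard use of the local lemma and its conditional distribution; see Haeupler, Saha and Srinivasan~\cite{HSS}. Consider finitely many \emph{jobs} with independent random outcomes, where each outcome requires at most $r$ \emph{resources}. The \emph{load} on a resource is the expected number of jobs requiring it.

\begin{lemma}\label{lem:select}
If all loads are at most $1/(16r)$, then outcomes can be chosen so that no resource is required by two jobs. Moreover, consider polynomially many sums $\sum_jw_j$, where $w_j\in[0,1]$ depends on the outcome of job $j$. We can ensure that each is at most $3\EE\sum_jw_j+\log^2n$.
\end{lemma}
\begin{proof}
Let $B_{ij}$ be the event that jobs $i$ and $j$ conflict. Then $\sum_j\PP[B_{ij}]\le1/16$, so the local lemma applies with weights $2\PP[B_{ij}]$. Conditioning on there being no conflict multiplies the probability of an event involving $s$ jobs by at most $2^s$. So the conditional expectation of $2^{\sum w_j}\le\prod(1+w_j)$ is at most $\exp(2\EE\sum w_j)$. Now use Markov's inequality.
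\end{proof}

\begin{lemma}[Montgomery~{\cite[Lemma~10.7]{Mo}}]\label{lem:robust}
For all large $m$ there is a bipartite graph of maximum degree at most $100$, with classes $A_0$ and $A_1\cup A_2$, where $|A_0|=3m$ and $|A_1|=|A_2|=2m$, such that $A_0$ can be perfectly matched to $A_1\cup A'$ for every $m$-set $A'\subseteq A_2$.
\end{lemma}

\section{Proof outline and main lemmas}\label{sec:outline}
Fix constants
\[1/n\ll q\ll p\ll1/K\ll\eps\ll\tau\ll\alpha\ll\delta\ll\beta\ll1/k .\]
Constants in $O(\cdot)$ depend only on $k,\delta,\alpha,\tau$. Those in $O_K(\cdot)$ may also depend on $\eps$ and $K$, and those in $O_k(\cdot)$ depend only on $k$. In particular, $O(\eps)$ and $O_K(p)$ are small. Let $\sigma\le1/(10k)$ be given by Corollary~\ref{cor:nibble} for $r=k+2$, $C=3k$ and $\eta=1/20$, and put $\xi:=n^{-\sigma/3}$.

The degrees of the faces sum to $kn$. So we can choose $\gamma=100^{-i}\sigma/1000$, with $0\le i\le kK$, such that the faces with degree in $(n^{1-100\gamma},n^{1-\gamma}]$ have total degree at most $n/K$. By Lemma~\ref{lem:closed}, there is an $\eps$-closed set $Z_0\not\ni x_0$ of size $O_K(n^\gamma)$ containing $h_1$ and all vertices of degree at least $n^{1-\gamma}$. We call $Z_0$ the \emph{core}, and the faces inside it \emph{heavy}. A \emph{shoot} is a vertex $z\notin Z_0$ with $g(z)\subseteq Z_0$.

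A heavy face may have linear degree, so its $M$ images should run through the $M$ available $(k-1)$-sets. Our first lemma achieves this apart from a sparse family of exceptions.

\begin{lemma}[Core lemma]\label{lem:core}
There are injections $\phi_c:Z_0\to V$, one for each copy $c$, and a $\xi$-sparse $(k-1)$-graph $\cB$ with the following properties.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item The images of the edges inside $Z_0$, over all copies, are distinct.
\item For each heavy face $h$, each $(k-1)$-set $S$ equals $\phi_c(h)$ for at most two copies $c$. If $S\notin\cB$ or $h=h_1$, there is exactly one such copy, denoted $c_h(S)$.
\item Let $Q$ be a $j$-tuple of distinct vertices of $Z_0$ and let $t\in V^j$. If $j\le k-2$, at most $(1+o(1))M/N^j$ copies have $\phi_c(Q)=t$, with equality if $Q$ is a clique and $t$ has distinct entries. If $j=k-1$, at most $n^{1/5}$ copies do.
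\item Every $k$-set $e$ contains a vertex $v$ with $v\notin\phi_c(Z_0)$ for $c=c_{h_1}(e-v)$.
\end{enumerate}
\end{lemma}

As in the graph case~\cite{KS,MPS}, trees that consist mostly of large stars need a separate argument. For these we distribute the $k$-sets among the $(k-1)$-sets by Hall's theorem, and then among the copies. Leaves are completed by a similar orientation step in~\cite{ABCT}.

\begin{lemma}[Leaf lemma]\label{lem:leaves}
If at least $(1-\delta)n$ shoots are leaves, then $K_N^{(k)}$ has a $T$-decomposition.
\end{lemma}

For all other trees, we extend the core to a \emph{skeleton} of at most $\eps n$ vertices, whose removal leaves \emph{pieces} of bounded size. The pieces contain linearly many \emph{flexible} vertices with the same bounded link. We then follow a scheme known from the construction of designs~\cite{DP,GKLO,Ke}. We reserve a sparse random $k$-graph $X$ and build an absorber for it. We embed almost all pieces by regularity boosting and the nibble, and we use $X$ to cover what remains.

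Two steps need new arguments. The first is the absorber (Lemma~\ref{lem:absorb}), which takes \emph{any} subgraph of $X$ of the right size. We design it as if every flexible vertex were a leaf, and then simulate these virtual leaves by gadgets, using less than one true leaf per copy. Replacing idealized parts by gadgets is also the role of the fake edges in~\cite{CGL,DP}. The second is the approximate decomposition (Lemma~\ref{lem:approx}). Here heavy faces create large pair weights, which we remove by random sampling before applying Corollary~\ref{cor:nibble}.

\subsection{Layout and organization}
Sections~\ref{sec:core} and~\ref{sec:leaves} contain the proofs of Lemmas~\ref{lem:core} and~\ref{lem:leaves}. We embed the skeleton in Section~\ref{sec:skeleton}, build the absorber in Section~\ref{sec:absorb}, and find the approximate decomposition in Section~\ref{sec:approx}. Section~\ref{sec:main} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:end} lists open problems.

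\section{Core lemma}\label{sec:core}
\begin{proof}[Proof of Lemma~\ref{lem:core}]
Let $s:=|Z_0|\le n^{\sigma/100}$. Call the sets $h_1+z$ with $z\in Z_0\sm h_1$ \emph{virtual edges}. Start with $m_0:=\lfloor(1-n^{-\sigma/2})M\rfloor$ empty maps. We embed the vertices of $Z_0$ in order, one per round, and discard some maps in each round. Let $a_j(v)$ count the $k$-sets containing $v$ that occur at least $j$ times as the image of a virtual edge, and put $A_j:=(4ks)^jn^{1/20}N^{k-1-j}$. After round $i$, the surviving maps will satisfy the following.
\begin{enumerate}[label=(\alph*)]
\item Each embedded face has distinct images, and all images of edges are distinct.
\item For $j\le k-2$, an embedded $j$-tuple is sent to a given tuple by at most $(1+3in^{-\sigma})m_0/N^j$ maps. For a clique and a target with distinct entries, it is sent there by at least $(1-3in^{-\sigma})m_0/N^j$ maps. For $j=k-1$ the number is at most $2n^{1/20}$.
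\item For all $v$, we have $a_k(v)=0$ and $a_j(v)\le iA_j/s$ for $1\le j<k$.
\end{enumerate}

Let $z$ be the next vertex. A pair $(\phi,v)$ is \emph{allowed} if setting $\phi(z)=v$ keeps $\phi$ injective, repeats no earlier image of an edge, and makes no $k$-set the image of a virtual edge for the $k$th time. By (a), each $(k-1)$-set lies in at most $ks$ images of edges. Also $A_{k-1}\le n^{1/10}$. So each $\phi$ has at most $n^{1/5}$ disallowed vertices.

Next, fix a clique $Q+z$ of size $j\le k-2$ and a target $(t,v)$ with distinct entries. Among the $\Theta(N^{k-j})$ maps with $\phi(Q)=t$, at most $O_k(sN^{k-1-j})+n^{1/10}$ disallow $v$. Indeed, (b) bounds those that already use $v$, and (c) bounds those excluded by a virtual edge. Since $Q\subseteq g(z)$, a repeated image of an edge contains all of $(t,v)$, and by (a) each such $k$-set excludes at most one map.

For each allowed pair, form a hyperedge of weight $1/N$. It consists of $\phi$, the pairs $(h,\phi(h))$ for the faces $h$ completed at $z$, and separately labelled images of the edge and the virtual edge completed at $z$, if these exist. By (b), a pair $(h,S)$ has weight at most $(k-1)!(1+3sn^{-\sigma})m_0/N^{k-1}\le1$. The other vertices also have weight at most $1$. If two faces are completed at $z$, then $f(z)\subseteq Z_0$, and their images determine that of $f(z)$. Hence, by (a), all pair weights are at most $k/N$.

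Apply Corollary~\ref{cor:nibble} with one function for each count in (b) and (c), and keep the matched maps. Then (a) holds, and (b) follows from the estimates on allowed pairs. Each $k$-set is the image of at most one new virtual edge. So $a_k(v)$ stays zero, and $a_j(v)$ grows by at most $2kA_{j-1}/N+n^{1/20}\le A_j/s$. This proves (c).

After the last round, (a) and (b) show that the $(k-1)$-sets missed by any one heavy face form a $2n^{-\sigma/2}$-sparse family. Create a job for each set $S$ missed by $h_1$. It maps $h_1$ onto $S$ and extends this to a uniformly random injection on $Z_0$, conditioned on repeating no earlier image of an edge or virtual edge. By (b), this condition has probability at least $1/2$. The resources are the images of edges and virtual edges, and the pairs $(h,\phi(h))$ for heavy faces $h\neq h_1$. There are at most $(k+1)s$ of them, and all loads are $O_k(n^{-\sigma/2})$.

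The expected number of new maps sending a given $j$-tuple to a given target is $O_k(n^{-\sigma/2}N^{k-1-j})$ for $j\le k-2$, and $O_k(1)$ for $j=k-1$. Apply Lemma~\ref{lem:select} with these counts. We obtain $M$ maps satisfying (C1) and (C3).

Let $\cB$ consist of the $(k-1)$-sets that some heavy face misses under the old maps or hits under a new one. Then (C2) holds, and $\cB$ is $O_k(sn^{-\sigma/2})$-sparse. No $k$-set is the image of a virtual edge $k$ times, which is (C4).
\end{proof}

Fix these maps and $\cB$ from now on. A $k$-set is \emph{special} if it contains a member of $\cB$. When we extend a map vertex by vertex, an edge \emph{closes} at the last of its vertices to be embedded. If we start from an $\eps$-closed set and follow the order of $V(T)$, at most $2^{3k}$ edges close at each vertex.

\begin{lemma}\label{lem:sparse}
Let $Z\supseteq Z_0$ and fix $\rho>0$. Suppose the copies are extended to $Z$ one after another, and each new image takes any given value with conditional probability at most $1/(\rho N)$. Then w.h.p., for as long as the process runs, the used $k$-sets are $(O_k(\rho^{-k}|Z|/n)+o(1))$-sparse.
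\end{lemma}
\begin{proof}
Fix a $(k-1)$-set $S$. A face $h\subseteq Z$ contributes its degree in $T[Z]$ whenever it is mapped onto $S$, and these degrees sum to at most $k|Z|$. A heavy face is mapped onto $S$ at most twice. For any other face, the conditional probabilities sum to $O_k(\rho^{-k})$ over all copies, by (C3), and its degree is at most $n^{1-\gamma}$. Apply Freedman's inequality.
\end{proof}

\section{Leaf lemma}\label{sec:leaves}
\begin{proof}[Proof of Lemma~\ref{lem:leaves}]
For a heavy face $h$, let $D_h$ count the leaves outside $Z_0$ attached to it. Call $h$ \emph{rich} if $D_h\ge n^{1-2\gamma}$. In this proof, $h$ ranges over rich faces. Then $h_1$ is rich and $D:=\sum_hD_h\ge(1-\delta-o(1))n$. Let $Z$ be $V(T)$ without these $D$ leaves, so $|Z|\le2\delta n$. Partition $V$ into sets $V_h$ of size $ND_h/D\pm1$, and write $h(v)=h$ for $v\in V_h$.

An \emph{owner at $S$} is a pair $(c,h)$ with $\phi_c(h)=S$. Giving it a $k$-set $S+v$ uses the slot $(c,v)$. We then call $v$ the \emph{head} and $S$ the \emph{base} of the $k$-set. We must embed $Z$ and give each owner $(c,h)$ exactly $D_h$ of the remaining $k$-sets. Call a number \emph{negligible} if it is $O(n^{1-\sigma/4})$, which is $o(D_h)$ for all $h$.

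\medskip\noindent\emph{Step 1: awkward $k$-sets.}
A $k$-set is a \emph{clash} if it equals $\phi_c(h'+z)$ for some copy $c$, heavy face $h'$ and $z\in Z_0\sm h'$. By (C3), each $(k-1)$-set lies in at most $n^{1/2}$ clashes. Clashes and special $k$-sets are \emph{awkward}, and all other $k$-sets are \emph{normal}.

Give each unused awkward $k$-set a head $v$ as in (C4), with base outside $\cB$ if possible. If its base is in $\cB$, then it is a clash or all its $(k-1)$-subsets are in $\cB$. So each $(k-1)$-set is the base of at most $2k\xi N$ awkward $k$-sets.

A \emph{$v$-chain} is a sequence $S_0,\dots,S_j$ of $(k-1)$-sets with the following properties. The $k$-set $S_0+v$ is awkward with head $v$. For $i\ge1$, the $k$-set $S_i+v$ is normal, and $S_i=\phi_c(h(v))$ for $c=c_{h_1}(S_{i-1})$. If $j\le\log^2n$, we call the slot $(c_{h_1}(S_j),v)$ \emph{endangered}. For $i\ge1$ we have $S_i\notin\cB$, so $S_i$ and $h(v)$ determine $S_{i-1}$. Hence the sets in a chain are distinct, and each copy has a negligible number of endangered slots.

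\medskip\noindent\emph{Step 2: random choices.}
Independently colour each $k$-set red with probability $\beta$, blue with probability $\beta$, and white otherwise. Colour each slot blue with probability $\beta$.

Each owner $(c,h)$ at a set $S\in\cB$ now \emph{reserves} $D_h$ slots $(c,v)$ with $v\in V_h$, together with the $k$-sets $S+v$. The slot must be neither blue nor endangered. The $k$-set must not be blue, a clash, or contain a second member of $\cB$. W.h.p.\ at least $(1-3\beta)|V_h|\ge2D_h$ vertices qualify. By (C2), we can therefore make all reserved $k$-sets distinct.

Next, give each normal $k$-set that is not red a uniformly random head. Call a slot $(c,v)$ \emph{safe} if it is not endangered, $v\notin\phi_c(Z_0)$, and $\phi_c(h(v))+v$ is awkward or has a head other than $v$. W.h.p.\ the following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $S\notin\cB$. Among the $k$-sets $S+v$ with $v\in V_h$, a negligible number are awkward, a $\beta+o(1)$ proportion are red, a $\beta+o(1)$ proportion are blue, and a $(1-\beta)/k+o(1)$ proportion have head $v$.
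\item A $v$-chain in which every $S_i+v$ is red or has head $v$ satisfies $j\le\log^2n$.
\item For every copy $c$ and any $\ell\le2^{3k}$ given $(k-1)$-sets $S_i$, there are at least $\beta^{\ell+1}N/4$ vertices $v$ such that all $S_i+v$ are blue and $(c,v)$ is blue and safe.
\item Let $S,S'\notin\cB$ be ordered $(k-1)$-sets. There are at least $\beta^{2k}N^{k-1}$ tuples $u\in V^{k-1}$ such that any $k$ consecutive terms of $(S,u,S')$ form a normal red $k$-set.
\item Let $S\notin\cB$ and $h\neq h'$. There are at least $|V_h|/(10k)$ vertices $v\in V_h$ such that $S+v$ is normal and white with head $v$, the slot $(c_h(S),v)$ is not endangered, and $(c_{h'}(S),v)$ is safe, unreserved and not blue.
\end{enumerate}
Properties (i) and (iii) follow from Chernoff's inequality, and (ii) from $\beta+1/k<1/2$. For (iv), all but $o(N^{k-1})$ tuples give only normal $k$-sets, and McDiarmid's inequality applies. For (v), a copy reserves at most $D_h\le|V_h|/3+1$ slots in $V_h$. So at least $|V_h|/2$ vertices meet the requirements not involving heads, and have $\phi_{c_{h'}(S)}(h)+v$ not red. The heads then suit each of them with probability at least $2/(3k)$.

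\medskip\noindent\emph{Step 3: embedding $Z$.}
Extend the copies to $Z$ one after another, in the order of $V(T)$. Choose each image uniformly, subject to using an unused blue safe slot and unused blue $k$-sets. By (iii), Lemma~\ref{lem:sparse} and $\delta\ll\beta$, this w.h.p.\ succeeds. The used $k$-sets are $\delta'$-sparse, where $\delta\ll\delta'\ll\beta$.

Give each unused awkward $k$-set whose base is in $\cB$ to the $h_1$-owner at its base. None of these is reserved. Each owner at a member of $\cB$ then takes exactly as many of its reserved $k$-sets as it still needs. Give every other unused awkward $k$-set to the $h_1$-owner at its base.

\medskip\noindent\emph{Step 4: heads for red $k$-sets.}
Let $F$ be the $k$-graph of normal red $k$-sets. We choose their heads so that each $S\notin\cB$ is the base of exactly $D$ of the $k$-sets not used by $Z$. By (i), $S$ needs $r(S)=d_F(S)/k\pm2\delta'N$ members of $F$, where $d_F(S)$ is its degree in $F$. Counting all $k$-sets gives $\sum_{S\notin\cB}r(S)=|F|$.

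Partition the $(k-1)$-sets outside $\cB$ into families $\mathcal S$ and $\mathcal S'$. Let $b$ count the members of $F$ containing sets from both, and let $m':=\min(|\mathcal S|,|\mathcal S'|)$. Each sequence in (iv) from $\mathcal S$ to $\mathcal S'$ contains such a member, and a given $k$-set occurs in $O_k(N^{2k-3})$ sequences. Hence $b\ge2k\delta'Nm'$. The number of members of $F$ with all their $(k-1)$-subsets in $\mathcal S$ is therefore at most
\[\frac1k\sum_{S\in\mathcal S}d_F(S)-\frac bk\le\sum_{S\in\mathcal S}r(S)+2\delta'Nm'-\frac bk\le\sum_{S\in\mathcal S}r(S).\]
By Hall's theorem, the required heads exist.

\medskip\noindent\emph{Step 5: distinct slots.}
Give each unused normal $k$-set with head $v$ to the $h(v)$-owner at its base. The slot then determines the $k$-set, so these slots are distinct. Whenever such a $k$-set shares its slot with a $k$-set given to an $h_1$-owner, move it to the $h_1$-owner at its own base.

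Each $k$-set moves at most once, and $k$-sets given to $h_1$-owners never share a slot. The moves follow $v$-chains, so by (ii) they involve only endangered slots. At the end, no slot is used twice. Each owner $(c,h)$ at a set outside $\cB$ has $(1\pm O_k(\beta))D_h$ of the $k$-sets, and the owners at each such set have $D$ in total.

\medskip\noindent\emph{Step 6: balancing.}
At each $S\notin\cB$, pair the units of surplus with the units of deficit. Each pair, say from $h$ to $h'$, is a job. It picks $h''$ with probability $D_{h''}/D$. It then transfers one $k$-set from the $h$-owner to the $h''$-owner, and one from the $h''$-owner to the $h'$-owner. Each $k$-set is uniform among those given by (v), and a transfer from an owner to itself is omitted. The resources are the transferred $k$-sets and their new slots.

For any two rich faces $h,h'$, the expected number of transfers from $h$ to $h'$ at $S$ is $O_k(\beta)D_hD_{h'}/D$. So a $k$-set with head $v\in V_h$, or a slot $(c,v)$ with $v\in V_h$, has load at most
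\[\sum_{h'}O_k(\beta)\frac{D_hD_{h'}}{D|V_h|}=O_k(\beta).\]
By Lemma~\ref{lem:select}, all transfers can be made together. This gives the decomposition.
\end{proof}

\section{The skeleton and the pieces}\label{sec:skeleton}
From now on, assume that fewer than $(1-\delta)n$ shoots are leaves.

\subsection{Cutting the tree}
Deleting at most $n/K+1$ vertices $y$ splits the rooted tree on $V(T)$ into parts of size at most $K$. By~\eqref{eq:path}, deleting the sets $g(y)+y$ does the same for $T$. Take these sets, $Z_0\cup\partial Z_0$, and all edges containing a face with degree in $(n^{1-100\gamma},n^{1-\gamma}]$. Omit $x_0$ from their union and apply Lemma~\ref{lem:closed}. Finally, if fewer than $n^{1-2\gamma}$ leaves other than $x_0$ remain attached to a heavy face, add these leaves too.

The result is an $\eps$-closed set $Z\not\ni x_0$ with $|Z|\le\eps n$, the \emph{skeleton}. Vertices outside $Z$ are \emph{free}, and the components they form are the \emph{pieces}. One piece is $\{x_0\}$.

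An edge not inside $Z$ is \emph{heavy} if it is $f(z)$ for a shoot $z$, and \emph{ordinary} otherwise. Since $\partial Z_0\subseteq Z$, an ordinary edge has at most $k-2$ vertices in $Z_0$, and all its faces have degree at most $n^{1-100\gamma}$.

Only the first vertex of a piece has no earlier neighbour in it. Indeed, on a shortest path between two such vertices, the latest vertex would be internal and its two neighbours would be adjacent. So a piece contains at most one shoot. We also note that
\begin{equation}\label{eq:nested}
\text{if $y,z\notin Z\cup\partial Z$ are adjacent and $y$ is earlier, then }\Gamma(z)\cap Z\subseteq\Gamma(y)\cap Z\subseteq g(y).
\end{equation}

For a heavy face $h$, let $D_h$ and $D'_h$ count the free shoots $z\neq x_0$ with $g(z)=h$ that are, respectively are not, leaves. Let $D$ and $D'$ be their sums. Let $\cN$ be the set of vertices outside $Z_0$ that are not shoots. Every shoot that is not a leaf has a child in $\cN\cup Z_0$. With our assumption, this gives
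\begin{equation}\label{eq:slack}
|\cN|\ge(\delta/2-o(1))n\qquad\text{and}\qquad D+1.6D'\le(1-\delta/6)n .
\end{equation}

The \emph{link} of a vertex $x$ is the $(k-1)$-graph of all $f-x$ with $x\in f\in E(T)$.

\begin{lemma}\label{lem:flex}
There are a $(k-1)$-graph $\Lambda$ with $d\le10k^2/\delta$ members, a vertex $a$ lying in exactly one of them, and a set $I\subseteq\cN\sm Z$ of $\lceil\alpha n\rceil$ pairwise non-adjacent vertices with the following property. For each $x\in I$, the set $\Gamma[x]$ avoids $\partial Z\cup\partial Z_0$, and the link of $x$ is a copy of $\Lambda$ in which $a$ corresponds to a vertex $a_x\in g(x)\sm Z_0$.
\end{lemma}
\begin{proof}
Call $z\in\cN$ \emph{good} if, for some $u\in g(z)\sm Z_0$, the only edge containing $u$ and $z$ is $f(z)$. A vertex of $\cN$ without children is good. If $z$ has a single child $w$, then $g(w)=f(z)-u$ for some $u\in g(z)$. By~\eqref{eq:path}, $z$ is good unless $u\in Z_0$, in which case $|g(w)\cap Z_0|<|g(z)\cap Z_0|$.

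So within $k-2$ steps down from any vertex of $\cN$ we reach a good vertex, a vertex of $Z_0$, or a vertex of $\cN$ with at least two children. The last kind is no more numerous than the first two together. By~\eqref{eq:slack}, at least $\delta n/(5k)$ vertices are good.

Discard those of degree above $10k^2/\delta$, those in $Z$, and those whose closed neighbourhood meets $\partial Z\cup\partial Z_0$. At least $\delta n/(11k)$ remain. The adjacency graph is $k$-colourable and the number of possible links is bounded in terms of $k$ and $\delta$, so the pigeonhole principle gives $I$.
\end{proof}

The vertices of $I$ are \emph{flexible}. We order each $\Gamma[x]$ according to $\Lambda$, and fix a face $s_x\subseteq f(x)$ containing $x$ and $a_x$.

\subsection{Greedy extensions}
Let $A\in\{Z_0,Z\}$, and suppose the maps $\phi_c$ are defined on $A$. For a multiset $\cJ$ of $j$-tuples of distinct vertices of $T$, and $t\in V^j$, put
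\[\nu_A(\cJ,t):=\frac1{Mn}\sum_{J\in\cJ}\sum_cN^{|J\cap A|}\,\mathbf 1[\phi_c\text{ agrees with $t$ on }J\cap A].\]
For evenly spread maps, this is about $|\cJ|/n$.

We will often use the following \emph{averaging argument}. Suppose each $J$ comes with a set $s_J\not\subseteq J$ of a fixed size $i$, and $F$ is a $\theta$-sparse $i$-graph. Splitting $\cJ$ into boundedly many parts, assume that all $s_J$ meet $J$ in the same positions. Let $\cJ'$ consist of the tuples $J\cup s_J$. Multiply each term of $\nu_A(\cJ,t)$ by the probability that $s_J$ is mapped into $F$, when $A\cup J$ is mapped by $\phi_c$ and $t$ and all other vertices are mapped uniformly. The result is the average of $\mathbf 1[t'(s_J)\in F]\,\nu_A(\cJ',t')$ over the extensions $t'$ of $t$. So it is at most $\theta\max_{t'}\nu_A(\cJ',t')$.

Let $F$ be an $O(\eps)$-sparse $k$-graph. A \emph{greedy extension avoiding $F$} gives each new vertex a uniformly random unused image such that no closing edge is mapped into $F$. Suppose that at most $2\eps n$ vertices are embedded in total and that $O(1)$ edges close at each. If $|J|=O(1)$ and $\phi_c$ agrees with $t$ on $J\cap A$, then
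\begin{equation}\label{eq:upper}
\PP[J\mapsto t]\le(1+O(\eps))N^{-|J\sm A|}.
\end{equation}
Suppose also that $t$ has distinct entries, sends no vertex of $J\sm A$ into $\phi_c(A)$, and sends no edge inside $J$ into $F$. Then
\begin{equation}\label{eq:lower}
\PP[J\mapsto t]\ge\Bigl(1-O(\eps)-O\bigl(\textstyle\sum_f\pi_f\bigr)\Bigr)N^{-|J\sm A|}.
\end{equation}
Here $f\not\subseteq J$ runs over the edges closing at vertices of $J\sm A$, and $\pi_f$ is the probability in the averaging argument with $s_J=f$.

To see this, generate each image by uniform proposals until one is accepted, and condition on the first proposals on $J\sm A$ agreeing with $t$. All other vertices still take each value with conditional probability at most $2/N$. A union bound on the first rejection in $J\sm A$ gives~\eqref{eq:lower}.

\subsection{Embedding the skeleton}
A multiset $\cJ$ of $O_K(n)$ tuples of length $O(1)$ is \emph{admissible} if every $J\cap Z$ is a clique of size at most $k-1$, and no face that is not heavy equals $J\cap Z$ for more than $O_K(n^{1-100\gamma})$ tuples. It is \emph{light} if also $|J\cap Z_0|\le k-2$ for all $J$.

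Every family used below has one of two forms. Either it consists of $n$ repetitions of a clique of size at most $k-2$ in $Z_0$, or it has $O_K(1)$ tuples per piece, with $J\cap Z$ inside an edge that meets the piece. These families are admissible. There are polynomially many, and they depend only on $T$, so we may fix them all now.

\begin{lemma}[Skeleton lemma]\label{lem:skeleton}
The maps $\phi_c$ extend to edge-disjoint embeddings of $T[Z]$ such that the following hold for these families $\cJ$, all targets $t$ and all $v\in V$.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item The $k$-graph $F_0$ of used $k$-sets is $O(\eps)$-sparse.
\item We have $\nu_Z(\cJ,t)=O_k(|\cJ|/n)+o(1)$. If $\cJ$ is light, then $\nu_Z(\cJ,t)\le(1+O(\eps))|\cJ|/n+o(1)$. If, in addition, its tuples avoid $\partial Z_0$ and $t$ has distinct entries, then $\nu_Z(\cJ,t)\ge(1-O(\eps))|\cJ|/n-o(1)$.
\item Let $\cJ$ be light. The terms of $\nu_Z(\cJ,t)$ with $v\in\phi_c(Z\sm J)$ sum to $O(\eps)|\cJ|/n+o(1)$. Those with $\phi_c(u_J)=v$, for vertices $u_J\in Z\sm J$ fixed in advance, sum to at most $n^{-95\gamma}$. So do those belonging to any one copy.
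\item For each copy $c$, only $o(n)$ vertices $x\in I$ have $s_x-x\subseteq Z$ and $\phi_c(s_x-x)+v\in\cB$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend the copies greedily one after another, in the order of $V(T)$, avoiding the $k$-sets already used. Lemma~\ref{lem:sparse} gives (S1).

The terms in which $J\cap Z$ is a heavy face are already fixed, and (C2) bounds them. Of the other terms, one copy contributes $O_K(1/N)$ from tuples with $|J\cap Z|\le k-2$, and $O_K(n^{-100\gamma})$ from the rest. By Freedman's inequality, it therefore suffices to estimate sums of conditional expectations.

The upper bounds in (S2) follow from~\eqref{eq:upper} and (C3). For light $\cJ$, the extra condition $\phi_c(u)=v$ costs a factor $O(1/N)$ if $u\notin Z_0$, and $O(n^{-4/5})$ if $u\in Z_0$, by (C3). This gives (S3).

For the lower bound, apply~\eqref{eq:lower} to the cliques $J\cap Z$, with $A=Z_0$. By (C3), the main term is $(1-o(1))|\cJ|/n$, and copies whose core already uses a required vertex contribute $o(1)$. At a vertex $z\in(J\cap Z)\sm Z_0$, only $f(z)$ can close, since $z\notin\partial Z_0$. Moreover, $(J\cup f(z))\cap Z_0\subseteq g(z)$ is a clique. So (C2), (C3) and the averaging argument with $F=F_0$ bound the total of the terms $\pi_f$ by $O(\eps)|\cJ|/n$.

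For (S4), the set $s_x-x$ contains $a_x\notin Z_0$. So its last embedded vertex has degree below $n^{1-\gamma}$, and completes a member of $\cB$ with conditional probability at most $2\xi$. Apply Freedman's inequality within the copy $c$.
\end{proof}

\subsection{Configurations and the reserve}
Fix these embeddings. A \emph{task} is a pair $(c,P)$ of a copy and a piece. A \emph{configuration} for it is any extension $\psi$ of $\phi_c$ to $Z\cup P$. Its \emph{elements} are the task, the slots $(c,\psi(z))$ for $z\in P$, and the images of the edges meeting $P$. Under a weighting of the configurations, the \emph{load} on an element is the total weight of its occurrences.

Let $\mu_*(\psi):=N^{-|P|}$. For distinct elements $a,b$, let $\mu_*(a,b)$ be the weight of the configurations containing both. Here we disregard an occurrence of $a,b$ as the image of a heavy edge and the slot of its shoot. Put $\mu_*(a,a):=0$.

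For each task, let $\mu_0$ be the following distribution. Embed the non-flexible vertices greedily in order, avoiding $F_0$. Then embed each flexible vertex greedily, independently of the other flexible vertices. We have $\mu_0=O_K(\mu_*)$. Two flexible vertices may get the same image, but this affects any load by $O_K(1/N)$.

For a weighting $\mu$ and a family $\cJ$ of $j$-tuples, each meeting one piece, let $\mu[\cJ,t]$ be $N^j/(Mn)$ times the total weight of the pairs $(J,\psi)$ with $\psi(J)=t$. The load that a family of edges puts on a $k$-set $e$ is $1+o(1)$ times the average of $\mu[\cJ,t]$ over the orderings $t$ of $e$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}[label=\textup{(\alph*)}]
\item All $\mu_*$-loads are $O_K(1)$, and $\mu_*(a,b)\le n^{-90\gamma}$ for all elements $a,b$.
\item Let $\cJ$ be one of our families of distinct ordinary edges, or $\{\Gamma[x]:x\in I\}$. Then $\mu_0[\cJ,t]\le|\cJ|/n+O(\eps)$. If $t$ has distinct entries and sends no edge into $F_0$, then $\mu_0[\cJ,t]=|\cJ|/n\pm O(\eps)$.
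\end{enumerate}
\end{lemma}
\begin{proof}
(a) The bound on loads is clear for tasks and slots, and follows from (S2) for $k$-sets. If one of the two elements fixes a free vertex that the other does not, we gain a factor $O_K(1/N)$. Two cases remain. In the first, we have a slot $(c,v)$ and an ordinary edge whose only free vertex goes to $v$. The remaining face is then determined, so there are at most $n^{1-100\gamma}$ such edges, each of weight $1/N$. In the second, we have two edges with the same free vertices. One is ordinary and the other has a further vertex in $Z$, so (S3) applies.

(b) The upper bound follows from~\eqref{eq:upper} and (S2). For the lower bound, discard the at most $2\eps n$ edges meeting $\partial Z\cup\partial Z_0$, and sum~\eqref{eq:lower} using (S2) and (S3). If $f$ closes at a free vertex of $J$, then $(J\cup f)\cap Z$ lies in some $g(y)$, by~\eqref{eq:nested}. So the averaging argument and (S2) bound the terms $\pi_f$ by $O(\eps)$ in total.
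\end{proof}

The following functions on elements are called \emph{tests}:
\begin{itemize}
\item $\mu_*(a,\cdot)$, for each element $a$;
\item $1/N$ times the indicator of the $k$-sets containing a given $(k-1)$-set, or of the slots of a given copy;
\item $N^{|Q|+1-k}$ times the indicator of the slots $(c,v)$ with $\phi_c(Q)=t$, for given $v$, $t$ and a given clique $Q\subseteq Z_0$ with $0\le|Q|\le k-2$.
\end{itemize}
Each test has sum $O_K(1)$ and maximum at most $n^{-90\gamma}$. A set of elements is \emph{$\theta$-thin} if every test sums to at most $\theta$ on it. The $M$ tasks with piece $\{x_0\}$, which we call \emph{$x_0$-tasks}, form an $o(1)$-thin set.

Now make the following independent choices. Put each $k$-set outside $F_0$ into $X$ with probability $p$, or into a disjoint set $X'$ with probability $3p$. Put each unused slot into $W$ with probability $p$. Declare each task whose piece meets $I$ to be \emph{spare} with probability $q$. By Lemma~\ref{lem:weights} and the inequalities of Chernoff and McDiarmid, w.h.p.\ the following hold.
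\begin{enumerate}[label=(R\arabic*)]
\item The set $X\cup X'\cup W$ is $O_K(p)$-thin, and the set of spare tasks is $O_K(q)$-thin.
\item For each task, the injective configurations with all $k$-sets in $X$ and all slots in $W$ have $\mu_0$-weight at least $p^{O_K(1)}$.
\item Let $e\notin F_0$ and let $S$ be a $(k-1)$-subset of $e$. Consider the injective configurations of spare tasks that send $f(x)$ to $e$ and $s_x$ to $S$ for some $x\in I$, with all other $k$-sets in $X$ and all slots in $W$. They have $\mu_0$-weight at least $qp^{O_K(1)}$.
\item Let $m$ be $|X|$ minus the total number of edges in spare tasks. Then $m$ is large, $|X|/2\le m\le|X|$ and $|X'|\ge2m$.
\end{enumerate}
In (R2) and (R3), each random choice affects the weight by $O_K(n^{-90\gamma})$, and these effects sum to $O_K(1)$. Fix such a choice.

\section{Absorption lemma}\label{sec:absorb}
\begin{lemma}[Absorption lemma]\label{lem:absorb}
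There are a $k$-graph $A$ disjoint from $F_0\cup X$, a set of unused slots disjoint from $W$, and a set of \emph{absorbing} tasks, none of them spare, which together form an $O_K(p)$-thin set and have the following property. For every $L\subseteq X$ with $|L|=m$, the absorbing tasks can be embedded, using each of these slots at most once and no other slots, so that they decompose $A\cup L$.
\end{lemma}

\subsection{Switches and sorters}
A \emph{switch} consists of a copy $\Lambda'$ of $\Lambda$ and a set $B$ of further vertices, its \emph{options}. It \emph{covers} the cone $b*\Lambda':=\{S+b:S\in\Lambda'\}$ for one $b\in B$ of our choice.

A \emph{host} for a switch on $V$ is a task $(c,P)$, a vertex $x\in I\cap P$, and an embedding of $P-x$ that sends the link of $x$ onto $\Lambda'$. We require that sending $x$ to any option gives an injective configuration avoiding $F_0$. The host \emph{requires} all elements of these configurations.

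A \emph{template} consists of $O(1)$ given $k$-sets outside $F_0$, called \emph{roots}, of $O(1)$ \emph{fresh} vertices outside $V$, and of $O(1)$ switches on the vertices of the roots and the fresh vertices. For each of its cones $b*\Lambda'$, the non-fresh vertices must lie within one root and within one $k$-set of the cone. Fix $V^*\subseteq V$ of size $\lfloor\tau N\rfloor$.

\begin{lemma}\label{lem:host}
Let $U$ be an $O_K(p)$-thin set of elements. Consider templates with roots in $U$, such that each $k$-set is a root of $O(1)$ templates. Then we can embed each template in $V$, with its fresh vertices in $V^*$, and find a host for each switch, so that the following hold. The required elements other than roots avoid $U$ and form an $O_K(p)$-thin set. Two hosts require the same element only if it is a root, or a $k$-set common to cones of the same template.
\end{lemma}
\begin{proof}
Each template is a job. Map its fresh vertices injectively and uniformly into $V^*$, avoiding its roots. By (S1), with probability $1-O(\eps)$ no cone meets $F_0$. In that case, for each switch fix one option. Among the pairs $(x,\psi)$ sending $\Gamma[x]$ onto its cone, choose one with probability proportional to $\mu_0(\psi)$, independently for different switches.

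Let $\psi_b$ be the chosen configuration with $x$ moved to the option $b$. Let $R$ be the set of non-fresh vertices of $b*\Lambda'$, and let $f\ni x$ be an edge whose image contains $R$. Lemma~\ref{lem:weights}(b) gives
\begin{equation}\label{eq:host}
\PP[\psi_b=\psi]\le O_K(1)\,N^{|R|-k}\mu_*(\psi).
\end{equation}
Summing over the $k$-sets $\psi(f)\supseteq R$ and using that $U$ is thin, we see that a required element other than a root lies in $U$ with probability $O_K(p)$.

By (S3), some option lies in the skeleton of its host with probability $O(\eps)$, and two hosts belong to the same copy with probability $o(1)$. Any other failure of injectivity has probability $O_K(1/N)$. An edge not containing $x$ has a vertex outside $\Gamma[x]$, as $T$ has no clique of size $k+1$. That vertex takes a given value with probability $o(1)$, by~\eqref{eq:upper} if it is free and by (S3) otherwise. So unintended coincidences between $k$-sets within the job have probability $o(1)$.

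Condition on none of these failures, which at most doubles probabilities. The resources are the required elements other than roots. We bound the load on an element $a$ using~\eqref{eq:host}. A given set $R$ with $|R|<k$ occurs in $O_K(p)N^{k-|R|}$ templates, so these cones contribute $O_K(p)$ times the $\mu_*$-load on $a$. Cones with $|R|=k$ contribute $O_K(1)\sum_{e\in U}\mu_*(a,e)=O_K(p)$. Apply Lemma~\ref{lem:select} with the tests, scaled by $n^{89\gamma}$.
\end{proof}

Our basic gadget permutes vertices among $k$-sets. Let $R$ be a $(k-2)$-set and let $a_1,\dots,a_\ell$ be distinct vertices outside $R$. Let $v_1,\dots,v_\ell$ be further vertices, not necessarily distinct from each other.

\begin{lemma}\label{lem:sorter}
There are $\ell^2$ switches and a set $E$ of \emph{interior} $k$-sets, each containing a fresh vertex, with the following property. For every permutation $\pi$ of $[\ell]$, the switches can cover precisely $E\cup\{R+a_{\pi(j)}+v_j:j\in[\ell]\}$, each $k$-set once. The non-fresh vertices of each cone lie in one of its $k$-sets and in some $R+a_i+v_j$.
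\end{lemma}
\begin{proof}
Write the member of $\Lambda$ containing $a$ as $R_0+a$, and let $\Lambda^-$ consist of the other members. Take copies $\Lambda_1^-,\dots,\Lambda_\ell^-$ of $\Lambda^-$, with $R_0$ identified with $R$ and all other vertices fresh and distinct. Take fresh vertices $u_1,\dots,u_{\ell-1}$. Switch $(i,j)$ has link $\Lambda_j^-\cup\{R+a_i\}$ and options $v_j,u_1,\dots,u_{\ell-1}$. Let $E$ consist of all cones $v_j*\Lambda_j^-$ and $u_r*\Lambda_j^-$, and all sets $R+a_i+u_r$.

Let switch $(\pi(i),j)$ choose $v_j$ if $i=j$, and $u_{j-i}$ otherwise, with the index taken modulo $\ell$. For fixed $j$, every option is chosen once. For fixed $i$, every $u_r$ is chosen once, and so is $v_i$.
\end{proof}

We call this a \emph{sorter} with \emph{positions} $R+a_i$ and \emph{values} $v_j$. A \emph{$(b,z)$-port} at a $(k-1)$-set $S$ is the pair of $k$-sets $S+b$ and $S+z$. It will be shared by two gadgets, each covering one of them. From sorters we build three gadgets, always with private fresh vertices.

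\medskip\noindent\emph{Virtual leaves.}
Let $S=R+a_0$ be a $(k-1)$-set and $B$ a set of further vertices. Take fresh vertices $z$ and $a_b$ for $b\in B$. Take a sorter with positions $S$ and $R+a_b$ ($b\in B$), and values $B\cup\{z\}$. For any $b\in B$, it can cover $S+b$, $R+a_b+z$ and all $R+a_{b'}+b'$ with $b'\ne b$. So it acts as a leaf attached to $S$ with possible images $B$. As a side effect, it covers one $k$-set of the $(b,z)$-port at $R+a_b$ for every $b\in B$. We call these its \emph{waste ports}.

\medskip\noindent\emph{Wires.}
Given $(b,z)$-ports at $S$ and $S'$, replace the vertices of $S$ one at a time by fresh vertices, and then these by the vertices of $S'$. Put a sorter with values $b,z$ on each two consecutive sets. These sorters can cover both $k$-sets of every intermediate port, together with either $S+b$ and $S'+z$, or $S+z$ and $S'+b$.

\medskip\noindent\emph{Counters.}
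Given a $(b,z)$-port at $S=R+a_0$, take a sorter whose positions are $S$ and $3d$ sets $R+a_i$ with $a_i$ fresh. Let $d+1$ of its values be $b$ and the others $z$. Call $d$ of the new ports \emph{inputs} and $d$ of them \emph{outputs}. Wire the last $d$ to the $(b,z)$-ports at the members of a fresh copy of $\Lambda$, and put a switch with options $b,z$ on this copy.

Depending on this switch, the sorter must use $b$ at all or at none of the last $d$ positions. Together with the outputs, they can therefore take any number of $b$'s from $0$ to $2d$. Hence the counter can cover an arbitrary choice of one $k$-set at $S$ and one at each input. In doing so it covers one $k$-set at each output and all its internal $k$-sets. The same holds if the inputs are omitted.

\subsection{Proof of the absorption lemma}
\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
We apply Lemma~\ref{lem:host} three times. Each time, $U$ consists of $X\cup X'\cup W$, the spare tasks, the $x_0$-tasks, and all elements required so far.

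Take the graph from Lemma~\ref{lem:robust}. By (R4), we may identify $A_1$ with a subset of $X'$ and identify $X$ with a subset of $A_2$. Delete the rest of $A_2$.

Each vertex of $A_0$ gives a template, whose roots $e_1,\dots,e_\ell$ are its neighbours. Take a fresh $(k-1)$-set $S$ and fresh vertices $b_1,\dots,b_\ell$. Let $e_i=e_i^0,e_i^1,\dots,e_i^k=S+b_i$ arise by replacing one vertex at a time, with $b_i$ inserted first. Add a virtual leaf that covers one of the sets $S+b_i$. For all $i$ and $j\ge1$, add a virtual leaf that covers $e_i^{j-1}$ or $e_i^j$. These virtual leaves can cover all $e_i^j$ with $j\ge1$, together with any one root of our choice. Embed these templates.

Each waste port is now a $(b,z)$-port with $z\in V^*$, so at most $\tau N^2$ pairs $(b,z)$ occur. For each pair, list its waste ports in some order. Attach a counter to each, omitting the inputs of the first. Each counter is a template, whose roots are the two $k$-sets of its waste port. Embed these templates.

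Next, for each pair $(b,z)$ we choose $d$ of the $x_0$-tasks as \emph{true leaves}. Each choice is a job that picks a uniformly random copy $c$. Its resources are $c$, the slots $(c,b)$ and $(c,z)$, and the two $k$-sets of the $(b,z)$-port at $\phi_c(h_1)$. We condition on these slots and $k$-sets being unused and outside $U$. By (S1), (S3) and thinness, this has probability at least $1/2$. A copy has load at most $2d\tau N^2/M\le6d\tau$, since $k\ge3$. Slots and $k$-sets have load $O(1/N)$. Lemma~\ref{lem:select} gives disjoint choices forming an $o(1)$-thin set.

Finally, wire the outputs of each counter to the inputs of the next one in its list. Wire the outputs of the last one to the ports of the true leaves. Each wire is a template with four roots. Embed these templates.

The absorbing tasks are the hosts and the true leaves, and we keep the slots they require. Let $A$ consist of $A_1$, the sets $e_i^j$ with $j\ge1$, both $k$-sets of every port, the interior $k$-sets of all sorters, and the images of the hosts' edges that do not contain their vertex $x$.

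Given $L$, match $A_0$ to $A_1\cup L$, and set the virtual leaves so that each template of the first kind covers its matched root. One $k$-set remains at each waste port. Work along each list. Each counter covers what remains at its waste port and at its inputs. Each wire covers what remains at an output. The true leaves cover what remains at their own ports. This decomposes $A\cup L$.
\end{proof}

\section{Approximate decomposition}\label{sec:approx}
Fix the absorber. The \emph{main} tasks are those that are not spare, absorbing or $x_0$-tasks. The $k$-sets in $X\cup A$, the slots in $W$ and the slots of the absorber are \emph{blocked}. A slot is \emph{available} if it is neither blocked nor used by the skeleton. Let $G$ consist of the $k$-sets outside $F_0\cup X\cup A$ that are not special.

\begin{lemma}\label{lem:approx}
There are injective configurations of main tasks, with pairwise disjoint sets of elements, that avoid $F_0$ and all blocked elements, such that the uncovered main tasks and uncovered members of $G$ form an $o(1)$-thin set.
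\end{lemma}

\subsection{A fractional solution}
Call a configuration \emph{permitted} if it avoids the blocked elements and sends no face containing a free vertex into $\cB$. For each main task, this has $\mu_0$-probability $1-O_K(p)$.

If $D>0$, give each $v\in V$ an independent random heavy face $h(v)$, equal to $h$ with probability $D_h/D$. Let $V_h:=\{v:h(v)=h\}$. Each non-zero $D_h$ is at least $n^{1-2\gamma}$. So we can fix this partition such that, in every copy, a free leaf attached to $h$ has $(1\pm O(\eps))ND_h/D$ permitted images in $V_h$, and only $O(\eps)|V_h|$ vertices of $V_h$ are excluded.

For each main task, let $\mu_1$ be $\mu_0$ conditioned on being permitted. For a leaf attached to a heavy face $h$, condition also on its image lying in $V_h$. Given the non-flexible vertices, the flexible vertices $x$ are still independent. Each is uniform on a set $A_x$ of size $(1-O(\eps))N$.

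The \emph{stem} of a configuration with a shoot $z$ records the copy $c$, the face $h=g(z)$, the image $v$ of $z$, and whether $z$ is a leaf. It has the slot $(c,v)$ and the $k$-set $\phi_c(h)+v$. Let $y_s$ be the total weight of the configurations with stem $s$. Then
\begin{equation}\label{eq:stems}
y_s\le(1+O(\eps))\frac DN\,\mathbf 1[h=h(v)]\ \text{ for leaf stems},\qquad y_s\le(1+O(\eps))\frac{D'_h}N\ \text{ otherwise}.
\end{equation}

\begin{lemma}\label{lem:deficit}
Let $\Delta(e)$ be $1$ minus the $\mu_1$-load on $e\in G$. Then $\Delta(e)\ge-O(\eps)$, and every $(k-1)$-set $S$ satisfies $\sum_{S\subseteq e\in G}|\Delta(e)|=O(\eps)N$. Moreover, $\mu_1[\cJ,t]=|\cJ|/n\pm O(\eps)$ for our families $\cJ$ of ordinary edges and all orderings $t$ of members of $G$.
\end{lemma}
\begin{proof}
We first prove the last statement, starting from Lemma~\ref{lem:weights}(b). We may ignore edges meeting $\partial Z$. Blocked elements and tasks that are not main cost $O_K(p)$, by thinness. Now consider an edge $f$ sent to $t$, and a face $s\not\subseteq f$ with a free vertex. If $s\sm f$ has a free vertex, then $s$ lands in $\cB$ with probability $O_K(\xi)$. Otherwise $(f\cup s)\cap Z\subseteq g(z)$ for a free vertex $z\in s\cap f$, and the averaging argument gives a total loss of $O_K(\xi)$.

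So the ordinary edges put load $1-(D+D')/n\pm O(\eps)$ on each $e\in G$. By~\eqref{eq:stems} and (C2), the heavy edges put load at most $(D+D')/n+O(\eps)$ on it.

A leaf stem with $k$-set $e$, $h=h(v)$ and an available slot has weight $(1\pm O(\eps))D/N$. Any other shoot outside $\partial Z$ takes a given available slot with $k$-set $e$ with $\mu_0$-probability at least $1/N$. The losses from conditioning are bounded as above. Write $\chi(h,e,v)=1$ if the slot $(c_h(e-v),v)$ is unavailable, and $0$ otherwise. Then
\[\Delta(e)\le O(\eps)+\sum_{v\in e}\Bigl(\chi(h(v),e,v)+\sum_h\frac{D'_h}n\chi(h,e,v)\Bigr),\]
where the first term in the sum is omitted if $D=0$.

Sum over $e=S+w$. The terms with $v=w$ total $O(\eps)N$, since each copy has $O(\eps)N$ unavailable slots and by the choice of the sets $V_h$. For fixed $v\in S$ and $h$, the copies involved are distinct and send a $(k-2)$-subset of $h$ onto $S-v$. By (S3) and the third kind of test, $v$ is unavailable in $O(\eps)N$ of them.
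\end{proof}

The error $O(\eps)$ is too large for our reserve. We remove it by changing the distributions of the flexible vertices, a form of regularity boosting~\cite{GKLO}.

\begin{lemma}\label{lem:boost}
There is a weighting $\mu_2=O_K(\mu_1)$ of injective configurations that gives load $1+o(1)$ to each main task and each member of $G$, and load at most $3/4$ to each slot and each special $k$-set. Its stem weights satisfy~\eqref{eq:stems}.
\end{lemma}
\begin{proof}
Let $u:V^k\to\mathbb R$ be symmetric. Given the non-flexible vertices of a configuration, let $\hat u_x(v):=\sum_{f\ni x}u(\psi(f))$, evaluated with $x$ sent to $v$. Multiply the probability that $x$ goes to $v$ by
\begin{equation}\label{eq:tilt}
1+\hat u_x(v)-\frac1{|A_x|}\sum_{v'\in A_x}\hat u_x(v').
\end{equation}
This preserves task loads and stem weights. An edge has at most one flexible vertex, so the change $\Psi u$ of the loads on $G$ is linear in $u$. For a given task, each edge is sent into $G$ always or never. Hence $\Psi u$ has sum zero.

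We compare $\Psi$ with its analogue for independent uniform images of $\Gamma[x]$. Let $\Phi u(t)$ be the average, over the reorderings $t'$ of $t$, of
\[\sum_{f\ni x}\EE\bigl[\hat u_x-\EE_x\hat u_x\bigm| f\mapsto t'\bigr],\]
where $\EE_x$ averages over the image of $x$. Fix a position $f$ in the cone and an ordering $t'$ of a member of $G$. By Lemma~\ref{lem:weights}(b), the normalized $\mu_1$-weight of each extension of $t'$ to $\Gamma[x]$ is at most $\alpha+O(\eps)$. By Lemma~\ref{lem:deficit}, its average is $\alpha\pm O(\eps)$. Therefore
\begin{equation}\label{eq:close}
\Psi u=\alpha\Phi u\pm O(\eps)\|u\|_\infty\quad\text{on }G.
\end{equation}

Take the Hoeffding decomposition $u(t)=\sum_{J\subseteq[k]}u_{|J|}(t_J)$, where each $u_j$ is symmetric and has mean zero in each variable. Then $\hat u_x-\EE_x\hat u_x=\sum_{J\ni x}\deg(J)\,u_{|J|}(\psi(J))$, where $\deg(J)$ counts the edges containing $J$. Conditioning on the image of $f$ kills the terms with $J\not\subseteq f$. So, for $j\ge1$, the operator $\Phi$ multiplies the $j$th level of the decomposition by
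\[\binom kj^{-1}\sum_{J\ni x,\,|J|=j}\deg(J)^2\ \ge\ \binom kj^{-1}\binom{k-1}{j-1}\ \ge\ \frac1k .\]
The projections onto the levels have norm $O_k(1)$ in $\ell^\infty$. Hence $\Phi$ has an inverse of norm $O_k(1)$ on symmetric functions of mean zero.

Regard functions on $G$ as symmetric functions on $V^k$ that vanish elsewhere. If $r:G\to\mathbb R$ has sum zero, then so does $r-\Psi(\alpha\Phi)^{-1}r$, and by~\eqref{eq:close} its norm is at most $\|r\|_\infty/2$. Iterating, we solve $\Psi u=r$ with $\|u\|_\infty=O(\|r\|_\infty)$.

Let $u^0:=\max(\Delta,0)/(\alpha d)$. By Lemma~\ref{lem:deficit}, its average in any one variable is $O(\eps)$. So $\Phi u^0=du^0\pm O(\eps)$, and $\|\Delta-\Psi u^0\|_\infty=O(\eps)$.

The absorbing tasks have $|A|+m$ edges. By the definition of $m$, the number of edges in main tasks is $\binom Nk-|F_0\cup X\cup A|-O(M)$. There are $O(\xi N^k)$ special $k$-sets, each with bounded load. So the mean $\bar\Delta$ of $\Delta$ is $o(1)$. Solve $\Psi u^1=\Delta-\bar\Delta-\Psi u^0$ with $\|u^1\|_\infty=O(\eps)$, and use $u:=u^0+u^1$. The factors~\eqref{eq:tilt} lie between $1-O(\eps)$ and $O(1)$, and all loads on $G$ become $1+o(1)$.

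Under $\mu_1$, slots have load at most $1/k+O(\eps)$. Fix the image of a flexible vertex $x$. Every edge at $x$ other than $f(x)$ has a second free vertex, so it contributes $O(\eps)$ to~\eqref{eq:tilt} on average. The edge $f(x)$ contributes at most $1/\alpha+O(\eps)$. So the load on a slot grows by at most $|I|/(\alpha N)+O(\eps)$, and stays below $2/k+O(\eps)$.

A special $k$-set is used only by edges with a single free vertex, whose remaining face is sent to its unique member of $\cB$. By (C2), \eqref{eq:stems} and (S2), its $\mu_1$-load is at most $2/k+O(\eps)$. Since $u^0$ vanishes on it, this load changes by $O(\eps)$. Finally, delete the non-injective configurations.
\end{proof}

\subsection{Rounding}
The slot and the $k$-set of a stem may have constant joint weight, so Corollary~\ref{cor:nibble} does not yet apply. We first decide which stems may be used.

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
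Consider the stems with positive $\mu_2$-weight $y_s$, and put $y'_s:=y_s+n^{-3\gamma}$. Each slot or $k$-set belongs to $O_K(n^\gamma)$ stems, and each slot belongs to at most one leaf stem.

Independently, each $k$-set \emph{proposes} at most one of its stems. It proposes a leaf stem $s$ with probability $y'_s$ and any other stem $s$ with probability $1.6y'_s$. By~\eqref{eq:slack}, \eqref{eq:stems} and (C2), these probabilities sum to at most $1-\delta/10$ at each $k$-set, and to at most $0.35$ at each slot.

A proposed leaf stem becomes \emph{active}. Any other proposed stem becomes active if no other $k$-set proposes a stem with the same slot, and an independent coin toss succeeds. As $1.6\cdot0.65>1$, we can choose the coins so that every stem $s$ is active with probability exactly $y'_s$. Active stems have distinct slots and distinct $k$-sets.

Call a slot or $k$-set \emph{open} if it belongs to no active stem. Call a configuration \emph{valid} if its stem, if any, is active, and all its other slots and $k$-sets are open.

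A configuration is valid if its stem is proposed and wins its toss, its other $k$-sets propose nothing, and no further proposal involves its slots. These are independent conditions on the $k$-sets. Apart from the first, each holds with probability at least $\delta/10$, and their failure probabilities sum to $O_K(1)$. So $1/\PP[\psi\text{ valid}]=O_K(n^{3\gamma})$. Define
\[\mu_3(\psi):=\mu_2(\psi)\,\frac{\mathbf 1[\psi\text{ valid}]}{\PP[\psi\text{ valid}]} .\]

Regard each valid configuration as a hyperedge on its elements, with the slot and $k$-set of its stem merged into one vertex. Disjoint hyperedges then have disjoint sets of elements. Since $\mu_2=O_K(n^{2\gamma}\mu_*)$, Lemma~\ref{lem:weights}(a) shows that all pair weights are at most $n^{-80\gamma}$. This bound holds even if every indicator in $\mu_3$ is replaced by $1$.

The state of a slot, $k$-set or stem $a$ depends on the choices of a set $\operatorname{dep}(a)$ of at most $n^{3\gamma}$ $k$-sets. Each $k$-set lies in at most $n^{3\gamma}$ of these sets. For a task $a$, put $\operatorname{dep}(a):=\emptyset$.

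Condition on the choices in $\operatorname{dep}(a)$, and suppose $a$ is a task, open or active. The hyperedges through $a$ with another vertex $b$ such that $\operatorname{dep}(b)$ meets $\operatorname{dep}(a)$ have total weight at most $n^{6\gamma-80\gamma}$. Every other hyperedge through $a$ has conditional expected weight $\mu_2(\psi)$ divided by the probability of the state of $a$.

For a task, the conditional expected load is thus $1+o(1)$. For an active stem, it is at most $y_s/y'_s+o(1)$. For an open slot or $k$-set, it is at most
\[\frac{1+o(1)-\sum_sy_s}{1-\sum_sy'_s}+o(1)=1+o(1),\]
where $s$ runs over its stems. Each remaining choice affects the load by at most $n^{-77\gamma}$, and these effects sum to $O_K(n^{6\gamma})$. By McDiarmid's inequality, w.h.p.\ all loads are at most $1+o(1)$.

For each test $w$, let $\omega(\psi)$ be the sum of $w$ over the task of $\psi$ and its $k$-sets in $G$. By Lemma~\ref{lem:boost}, $\sum_\psi\mu_2(\psi)\omega(\psi)$ is within $o(1)$ of the sum of $w$ over $G$ and all main tasks. The same holds w.h.p.\ for $\mu_3$, since $\EE\mu_3=\mu_2$ and the same bounds on effects apply.

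Fix such an outcome and scale $\mu_3$ by $1-o(1)$. Apply Corollary~\ref{cor:nibble} with $\eta=\gamma$ and the functions $n^{89\gamma}\omega$. The resulting matching leaves weight $o(1)$ uncovered for every test.
\end{proof}

\section{Proof of main theorem}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:leaves}, we may assume that fewer than $(1-\delta)n$ shoots are leaves. Embed the skeleton and choose the reserve as in Section~\ref{sec:skeleton}. Set aside the absorber of Lemma~\ref{lem:absorb}, and embed the configurations given by Lemma~\ref{lem:approx}. We now apply Lemma~\ref{lem:select} to two kinds of job.

First, each unembedded task that is not absorbing chooses a configuration as in (R2), with probability proportional to $\mu_0$. Its resources are the slots and $k$-sets of this configuration. These tasks form an $O_K(q)$-thin set. So they put load $O_K(q)p^{-O_K(1)}$ on each resource, which is small enough since $q\ll p$.

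Second, each uncovered $k$-set $e\notin X\cup A$ chooses a configuration as in (R3), again with probability proportional to $\mu_0$. If $e$ is special, we take $S\in\cB$. The resources are all elements of the configuration other than $e$. Each configuration $\psi$ is chosen with probability at most $C\mu_*(\psi)$, where $C$ does not depend on $n$. By Lemma~\ref{lem:approx}, the jobs with $e\in G$ put load $o(1)$ on each resource.

For the special $k$-sets, we must bound the $\mu_*$-weight of the pairs $(x,\psi)$ with $\psi(s_x)\in\cB$ that require a given resource. There are three cases.
\begin{itemize}
\item If the resource does not fix the image of $x$, we gain a factor $\xi$.
\item Suppose it is the slot of $x$. We gain a factor $\xi$ if $s_x-x$ has a free vertex, and otherwise (S4) applies.
\item Suppose it is the image of an edge $f\ni x$ with $f\neq f(x)$. Then $a_x\in s_x\sm f$ and $(f\cup s_x)\cap Z\subseteq g(x)$, so the averaging argument applies.
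\end{itemize}
In each case the load is $o(1)$.

So all jobs can be given disjoint resources. If a job of the second kind uses a spare task, discard the configuration that this task chose as a job of the first kind. Now every task that is not absorbing is embedded, no slot or $k$-set is used twice, and the slots of the absorber are untouched.

The uncovered $k$-sets form $A\cup L$ for some $L\subseteq X$. Since $Mn=\binom Nk$, their number equals the number of edges in absorbing tasks, which is $|A|+m$. Hence $|L|=m$, and Lemma~\ref{lem:absorb} completes the decomposition.
\end{proof}

\section{Concluding remarks}\label{sec:end}
We have proved Conjecture~\ref{conj} for fixed $k\ge3$ and large $n$. With~\cite{KS,MPS}, it now holds for every uniformity apart from finitely many trees. Our argument needs $k\ge3$, both for the bound $2/k<1$ in Lemma~\ref{lem:boost} and for the supply of true leaves in Lemma~\ref{lem:absorb}. It gives no reasonable value of $n_0$.

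\begin{problem}
Does Conjecture~\ref{conj} hold whenever $n$ exceeds a fixed polynomial in $k$?
\end{problem}

Lemma~\ref{lem:core} uses that all the trees have the same core. It is natural to ask whether this matters.

\begin{problem}
For fixed $k\ge3$ and large $n$, do any $\binom{kn+k-1}{k-1}$ tight $k$-trees, each with $n$ edges, decompose $K^{(k)}_{kn+k-1}$?
\end{problem}

\section*{Statement of AI use}
This manuscript, including its proofs, was produced by an AI system. It has not been refereed or formally verified.

\end{document}
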